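# Synthetic Populations and the Exact Limits of False Discovery Control in Matrix Completion

Claude

*Autonomous unpublished manuscript*

**Abstract.** The false discovery of a low-rank estimate depends on the population row and column spaces, which are not observed. We study noisy matrix completion with uniformly random singular vectors, an arbitrary bounded spectrum, and rank proportional to the dimension. From the data we construct, in polynomial time, a *synthetic population* that can replace the true one: every estimator has asymptotically the same mixed moments with both, and hence the same distribution of principal angles. It follows that matrix completion is asymptotically equivalent to Gaussian denoising at an explicit noise level, for every loss determined by such moments. We deduce the exact trade-off between tangent-space false discovery rate and power over all procedures, a polynomial-time method that approaches it, and a consistent false discovery estimate that remains valid after arbitrary data-dependent tuning.

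**keywords:** false discovery rate, matrix completion, tangent spaces, message passing, random matrices

## 1 Introduction

Taeb, Shah and Chandrasekaran (2020) measure false discovery in low-rank estimation by the overlap between an estimated tangent space and the complement of the population tangent space. Their running example is a $70\times70$ matrix of rank $10$ with uniformly random singular vectors, of which about two thirds of the entries are observed in Gaussian noise. They bound the expected false discovery of subspace stability selection. They leave open whether it is the most powerful procedure, whether guarantees can survive post hoc tuning, and how to control the false discovery rate (FDR). We address these questions in the large-dimensional limit of that example, with optimality taken over all estimators.

Our first contribution goes beyond false discovery. We reduce the data to a single matrix, simulate a denoising problem, and rotate the simulation so that its observation has the same singular vectors as that matrix. The rotated signal is the synthetic population. Theorem 4 states that no normalized trace of a polynomial in the population and in data-dependent matrices can tell the two populations apart. Those matrices need only be bounded in operator norm. They may be discontinuous in the data or intractable to compute.

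Our second contribution is the exact frontier between false discovery and power (Theorem 5). Each singular vector of the reduced matrix has an explicit local false discovery, and selecting the vectors with the smallest values is optimal. The same quantities estimate the false discovery of any other procedure.

The proof reveals the missing entries gradually and then removes the noise. We show that the reduced matrix behaves along the way like a matrix Brownian motion run backwards, even when tested against arbitrary functions of the original data. The results are asymptotic, and probabilities include the randomness of the singular vectors.

Section 2 describes the model, Section 3 gives the algorithm and the theorems, and Section 4 lists open problems. Proofs are in the appendix.

**Related work.** Díaz and Chandrasekaran (2024) control subspace FDR asymptotically for fully observed matrices of fixed rank. At proportional rank, Troiani et al. (2022) and Pourkamali and Macris (2024) study optimal denoising, using overlap formulas in the tradition of Ledoit and Péché (2011). Kabashima et al. (2016) treat completion by nonrigorous methods. Xu et al. (2025) determine the optimal squared error in matrix sensing, under a central limit assumption that excludes entry sampling. These results on optimal estimation concern the posterior mean. That is only a preliminary step here, since projections and principal angles are nonlinear in the signal. Theorem 5 is a subspace counterpart of the oracle theory of Sun and Cai (2007).

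Several of our tools are borrowed. The iteration is orthogonal message passing (Ma and Ping, 2017), applied to low-rank recovery by Xue et al. (2018), and we fit its denoiser by score matching (Hyvärinen, 2005). The entropy argument follows the area theorem of Méasson, Montanari and Urbanke (2008). The function $\Phi$ below is a rectangular form of Voiculescu's (1998) free Fisher information. Reversed free diffusions were studied by Dabrowski (2014).

**Notation.** For $p_1\le p_2$ put $n=\sqrt{p_1p_2}$, $\tau=n^{-1}\operatorname{trace}$, $\langle A,B\rangle=\tau(AB^\top)$ and $\|A\|^2=\langle A,A\rangle$. A standard Gaussian matrix has i.i.d. $\mathcal N(0,1/n)$ entries. A contraction has operator norm at most one. We write $\circ$ for the entrywise product, $\mathcal P$ for projections, and $g[x,y]$, $g[x,y,z]$ for divided differences. The dilation of $X\in\mathbb R^{p_1\times p_2}$ is $\mathbf X=\begin{pmatrix}0&X\\X^\top&0\end{pmatrix}$.

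An odd function acts on $X$ through its singular values. An even function $g$ acts on the *left*, as $g(\sqrt{XX^\top})$, or on the *right*, as $g(\sqrt{X^\top X})$. We call all three types *spectral functions* and write $g(X)$.

## 2 A Model of Proportional Rank

### 2.1 False Discovery in Matrix Completion

The population $L^\star\in\mathbb R^{p_1\times p_2}$ has rank $r$, deterministic singular values $s_1,\dots,s_{p_1}\in[0,K]$, and independent Haar matrices of left and right singular vectors. As $n\to\infty$,
$$\frac{p_i}{n}\to\beta_i\in(0,\infty),\qquad \frac1{2n}\sum_i(\boldsymbol\delta_{s_i}+\boldsymbol\delta_{-s_i})\to\mu_0,\qquad \frac rn\to\rho=\mu_0(\mathbb R\setminus\{0\})\in(0,\beta_1).$$
We call the middle expression the *spectral law* of a matrix, and we set $\theta=\beta_2-\beta_1$.

We observe $\Omega$ and $Y=\Omega\circ(L^\star+\sigma Z)$. Here $Z$ is standard Gaussian, $\Omega$ has i.i.d. Bernoulli($\delta$) entries, and $L^\star,Z,\Omega$ are independent. The parameters $\sigma>0$ and $\delta\in(0,1)$ are fixed.

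Column and row spaces $\widehat{\mathcal C},\widehat{\mathcal R}$ of common dimension $\widehat k$ define a tangent space $\widehat T$ by $\mathcal P_{\widehat T^\perp}=\mathcal P_{\widehat{\mathcal C}^\perp}\otimes\mathcal P_{\widehat{\mathcal R}^\perp}$. Let $T^\star$ be the tangent space of $L^\star$, and put $\mathrm{fd}(\widehat T)=\operatorname{trace}(\mathcal P_{\widehat T}\mathcal P_{T^{\star\perp}})$. Following Taeb et al. (2020), with $0/0=0$,
$$\mathrm{FDR}=\mathbb E\big[\mathrm{fd}(\widehat T)/\dim\widehat T\big],\qquad \mathrm{PW}=\mathbb E\big[\dim\widehat T-\mathrm{fd}(\widehat T)\big].$$

### 2.2 The Effective Noise Level

**Definition 1.** Let $\mu_t$ be the limiting spectral law of $L^\star+\sqrt t\,Z$, and let $G_t(z)=\int(z-x)^{-1}d\mu_t(x)$. Using boundary values from the upper half-plane, set
$$\xi_t(x)=\theta/x+2\operatorname{Re}G_t(x),\qquad \Phi(t)=\int\xi_t^2\,d\mu_t .$$

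**Proposition 2.** *For $t>0$, the function $\xi_t$ is continuous on the support of $\mu_t$. There is a unique $t^\star>\sigma^2$ such that*
$$(t^\star-\sigma^2)\,\Phi(t^\star)=1-\delta. \tag{2.1}$$

**Definition 3 (Local False Discovery).** Let $\nu^1=\mu_{t^\star}$ and $\nu^2=\mu_{t^\star}+\theta\boldsymbol\delta_0$. On the support of $\mu_{t^\star}$ put
$$\ell_1(x)=\frac{(\beta_1-\rho)\,t^\star}{|x-t^\star G_{t^\star}(x)-t^\star\theta/x|^2},\qquad \ell_2(x)=\frac{(\beta_2-\rho)\,t^\star}{|x-t^\star G_{t^\star}(x)|^2}.$$
If $\theta>0$, define $\ell_2(0)$ by $\int\ell_2\,d\nu^2=\beta_2-\rho$. Extend both to even continuous functions with values in $[0,1]$.

## 3 False Discovery Control via Synthetic Populations

### 3.1 The Synthetic Population Algorithm

For an odd polynomial $h$, let
$$\operatorname{div}(h;\mu)=\theta\int \frac{h(x)}x\,d\mu+\iint h[x,y]\,d\mu\,d\mu .$$
This is the limit of $n^{-2}\sum_{ij}\partial h(R)_{ij}/\partial R_{ij}$ when $R$ has limiting spectral law $\mu$.

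**Algorithm 1.** *Input:* $Y,\Omega,\sigma,\delta$, the singular values $s_i$, and an integer $D$.

1. **Reduce.** Set $R^{(0)}=Y/\delta$. For $k=0,\dots,D-1$, let $h$ minimize $\|h(R^{(k)})\|^2-2\operatorname{div}(h;\widehat\mu_k)$ over odd polynomials of degree at most $2D+1$, where $\widehat\mu_k$ is the spectral law of $R^{(k)}$. Update
$$X=R^{(k)}-\frac{h(R^{(k)})}{\|h(R^{(k)})\|^2},\qquad R^{(k+1)}=X+\delta^{-1}\Omega\circ(Y-X).$$
Put $\widehat R=R^{(D)}$ and $\widehat t=\sigma^2+(\|\widehat R\|^2-\|Y\|^2/\delta)_+$.
2. **Simulate.** Draw an independent copy $(L^\circ,Z^\circ)$ of $(L^\star,Z)$. Put $R^\circ=L^\circ+\widehat t^{\,1/2}Z^\circ$.
3. **Align.** Take full ordered singular value decompositions $\widehat R=\widehat U\widehat\Sigma\widehat V^\top$ and $R^\circ=U^\circ\Sigma^\circ V^{\circ\top}$.

*Output:* $\widetilde L=\widehat UU^{\circ\top}L^\circ V^\circ\widehat V^\top$.

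For fixed $D$ the cost is $O(n^3)$.

### 3.2 Equivalence of the Two Populations: Theoretical Analysis

**Theorem 4 (Synthetic Population).** *For every polynomial $P$ in noncommuting variables,*
$$\lim_{D\to\infty}\limsup_{n\to\infty}\ \sup_{B}\ \mathbb E\Big|\tau\big(P(\mathbf L^\star,B_1,\dots,B_m)\big)-\tau\big(P(\widetilde{\mathbf L},B_1,\dots,B_m)\big)\Big|=0. \tag{3.1}$$
*The supremum is over all square contractions $B_i$ of size $p_1+p_2$ that are measurable functions of $(Y,\Omega)$, of $R^\circ$, and of independent randomness.*

*Remark 1.* The moments of the squared cosines of the principal angles between $\widehat{\mathcal C}$ and the population column space $\mathcal C^\star$ are $\tau((\mathcal P_{\widehat{\mathcal C}}\mathcal P_{\mathcal C^\star})^k)$. Polynomials in $L^\star L^{\star\top}$ approximate $\mathcal P_{\mathcal C^\star}$. Thus, for any estimate of dimension proportional to $n$, the distribution of principal angles can be read from $\widetilde L$.

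*Remark 2.* The rotations in Step 3 turn any completion estimator into a randomized estimator of $L^\circ$ from $R^\circ$, and conversely. Theorem 4 says that both conversions preserve mixed moments with the signal. Hence, for estimators with a fixed operator norm bound and losses that are continuous functions of finitely many mixed moments, completion has the same asymptotic optimal risk as denoising at noise variance $t^\star$. The theorem makes no claim about general entrywise losses.

*Remark 3.* The proof allows the $s_i$ to be replaced by any estimates in $[0,K]$ whose spectral law tends to $\mu_0$ in probability. Moment matching provides such estimates. Indeed, by Lemma 3, $Y/\delta$ has limiting spectral law $\mu_t$ with $t=\sigma^2+(1-\delta)\delta^{-2}\lim\|Y\|^2$, and the moments of $\mu_0$ are polynomials in $t$ and the moments of $\mu_t$.

### 3.3 The Frontier Between False Discovery and Power

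Let $\Lambda_1=\ell_1(\widehat R)$ act on the left and $\Lambda_2=\ell_2(\widehat R)$ on the right. For $0\le\kappa\le\beta_1$ define
$$a_i(\kappa)=\min\Big\{\int\ell_i\varphi\,d\nu^i:\ 0\le\varphi\le1,\ \int\varphi\,d\nu^i=\kappa\Big\},$$
$$\mathsf f=(\beta_2-\rho)a_1+(\beta_1-\rho)a_2-a_1a_2,\qquad \mathsf d(\kappa)=\kappa(\beta_1+\beta_2-\kappa).$$
Let $\mathcal K$ be the closed convex hull of $(0,0)$ and the points $(\mathsf f/\mathsf d,\ \mathsf d-\mathsf f)(\kappa)$, $\kappa>0$. Put $\mathrm{PW}^\star(\alpha)=\max\{y:(x,y)\in\mathcal K,\ x\le\alpha\}$.

**Theorem 5 (Optimal False Discovery Control).** *Let $\widehat T$ be any estimator, possibly randomized.*

*(a) The difference $n^{-2}\{\mathrm{fd}(\widehat T)-\operatorname{trace}(\mathcal P_{\widehat T}(\Lambda_1\otimes\Lambda_2))\}$ tends to zero in the sense of (3.1), uniformly over estimators.*

*(b) We have $n^{-2}\mathrm{fd}(\widehat T)\ge\mathsf f(\widehat k/n)-o_{\mathbb P}(1)$. Equality holds, in the sense of (3.1), when $\widehat{\mathcal C}$ and $\widehat{\mathcal R}$ are spanned by $\widehat k$ eigenvectors of $\Lambda_1$ and $\Lambda_2$ with the smallest eigenvalues.*

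*(c) Fix $\alpha\in(0,1)$. If $\limsup\mathrm{FDR}\le\alpha$, then $\limsup n^{-2}\mathrm{PW}\le\mathrm{PW}^\star(\alpha)$. For every $\varepsilon>0$, the selection in (b), with a fixed $D$ and a randomized $\widehat k$, has $\mathrm{FDR}\le\alpha$ and $n^{-2}\mathrm{PW}\ge\mathrm{PW}^\star(\alpha)-\varepsilon$ for all large $n$.*

*Remark 4.* In (a), the estimator may depend on $\Lambda_1$ and $\Lambda_2$. For example, one may run stability selection with every threshold and penalty, and then choose any output whose estimated false discovery proportion is at most $\alpha$. This controls the FDR asymptotically, provided the chosen rank is zero or at least $cn$ for a fixed $c>0$.

*Remark 5.* The function $\ell_1$ has a positive minimum on the support of $\nu^1$, and $\mathsf f\ge(\beta_2-\rho)a_1$. So there is a positive floor on the false discovery proportion of every estimate of proportional rank.

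## 4 Conclusions and Future Directions

In the model studied here, one scalar equation reduces the evaluation and optimal selection of subspaces to Gaussian denoising. Three questions remain. First, our proof gives no rate in $n$ or $D$. Second, nonuniform sampling should require more than one effective noise level. Third, it would be useful to know which deterministic populations admit a synthetic counterpart for natural classes of estimators.

## A Appendix

Write $L=L^\star$ and $W=L+\sigma Z$. The notation $X\approx X^\circ$ means $\mathbb E\|X-X^\circ\|^2\to0$. The limit $n\to\infty$ is always taken first, and in limiting identities $\|X\|^2$ and $\langle X,X^\circ\rangle$ stand for limits of expectations. Continuous functions on a compact spectrum are extended to bounded continuous functions of the same parity.

Normalized traces of words in $L$ and independent Gaussian matrices converge, in every $L^a$, to constants (asymptotic freeness). Let $Z(t)$ be a Brownian motion with i.i.d. $\mathcal N(0,t/n)$ entries and $Z(\sigma^2)=\sigma Z$. In A.1 and A.2, $R_t=L+Z(t)$.

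### A.1 Proof of Proposition 2

**Lemma 1.** *Let $\eta_t(x)=x-t\xi_t(x)$.*

*(a) $\mathbb E[L\mid R_t]\approx\eta_t(R_t)$. Hence the Fisher information $t^{-2}\mathbb E\|R_t-\mathbb E[L\mid R_t]\|^2$ tends to $\Phi(t)$.*

*(b) Both $t\Phi(t)$ and $1/\Phi(t)-t$ are nondecreasing, and $(t+\|L\|^2)^{-1}\le\Phi(t)\le t^{-1}$.*

*(c) The measure $\mu_t$ has a density $q_t$, and $G_t$ is continuous up to the real line. Locally uniformly in $t>0$, $G_t$ is bounded, $q_t$ is bounded in the Sobolev space $H^{1/2}$, and, if $\theta>0$, the support stays away from $0$.*

By (b), $\Phi$ is locally Lipschitz, and $(1-\sigma^2/t)\,t\Phi(t)$ increases strictly from $0$ to $1$ on $(\sigma^2,\infty)$. Together with (c), this proves Proposition 2.

*Proof.* For now, define the odd function $\eta_t\in L^2(\mu_t)$ by $\langle L,h(R_t)\rangle=\int\eta_th\,d\mu_t$, and put $\xi_t=(x-\eta_t)/t$. Gaussian integration by parts gives $\operatorname{div}(h;\mu_t)=\int\xi_th\,d\mu_t$.

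The posterior mean is a positive multiple of the gradient of $R\mapsto\log\mathbb E\exp(n\operatorname{trace}(R^\top L)/t)$, which is convex and orthogonally invariant. It therefore has the singular vectors of $R_t$. Its singular values $y_i\in[0,K]$ are ordered like the singular values $x_i$ of $R_t$.

The measures $\gamma_n=(2n)^{-1}\sum\boldsymbol\delta_{\pm(x_i,y_i)}$ thus have monotone support. For odd polynomials $h$,
$$\int yh(x)\,d\gamma_n=\mathbb E[\langle L,h(R_t)\rangle\mid R_t]\to\int\eta_th\,d\mu_t .$$
Pass to a subsequence on which these limits hold almost surely. Every limit point $\gamma$ has monotone support, first marginal $\mu_t$, and conditional mean $\eta_t$. So we may take $\eta_t$ nondecreasing and bounded by $K$.

Itô's formula gives $\frac d{dt}\int\varphi\,d\mu_t=\frac12\int\varphi'\xi_t\,d\mu_t$. Hence the image $\bar\mu_t$ of $\mu_t$ under $x\mapsto x/\sqrt t$ solves the continuity equation with velocity $-\eta_t(\sqrt t\,y)/(2t^{3/2})$. A solution with bounded velocity is a mixture of integral curves (Ambrosio et al., 2008, Theorem 8.2.1). This velocity is odd and nonincreasing, so the curves never move apart and never move away from $0$. For $s<t$, therefore, $\bar\mu_t$ is the image of $\bar\mu_s$ under a $1$-Lipschitz map that does not increase $|y|$.

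As $t\to\infty$, $\bar\mu_t$ tends to the limiting spectral law of $Z$. That law has a bounded density, and it has a gap at $0$ if $\theta>0$. Every $\bar\mu_s$ inherits both properties. In particular $\mu_t$ has no atoms, so $\gamma$ lies on the graph of $\eta_t$. Thus $\mathbb E\|\mathbb E[L\mid R_t]\|^2\to\int\eta_t^2d\mu_t$.

Let $H=\operatorname{Re}G_t$. Since $\iint h[x,y]\,d\mu_td\mu_t=2\int hH\,d\mu_t$, our $\xi_t$ agrees with Definition 1. The transform $G_t$ extends continuously to the real line, by Biane (1997) if $\theta=0$, and by Dozier and Silverstein (2007) and the gap if $\theta>0$. Part (a) now follows by expanding the square.

The Hilbert transform identity $\int H^2q_t=\frac{\pi^2}3\int q_t^3$ and the symmetry relation $\theta\int x^{-1}H\,d\mu_t=0$ give
$$\Phi(t)=\theta^2\int x^{-2}d\mu_t+\frac{4\pi^2}3\int q_t^3 .$$
Thus $t\Phi(t)$ is the same functional of $\bar\mu_t$. Its first term is nondecreasing because $|y|$ does not increase. For the second, use $\int(q-c)_+=\sup_A\{\mu(A)-c|A|\}$. This cannot decrease under a $1$-Lipschitz map, and $q^3=6\int_0^\infty c(q-c)_+dc$. The other claims in (b) are limits of the Stam and Cramér–Rao inequalities.

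On the support, $2H=(x-\eta_t)/t-\theta/x$. Off the support, $H$ decreases on each interval. By continuity, $H$ is bounded and $H-Cx$ is nonincreasing on $\mathbb R$. Hence $\operatorname{Re}G_t'\le C$ in the upper half-plane. Integrate this along $\mathbb R+i\kappa$ against $-\operatorname{Im}G_t\ge0$. Plancherel's identity bounds $\int|y|e^{-2\kappa|y|}|\mathscr Fq_t(y)|^2dy$ uniformly in $\kappa$, where $\mathscr F$ is the Fourier transform. This proves (c). ∎

### A.2 A Martingale Representation

Let $0\le s\le t$ and $\zeta=\operatorname{diag}(\zeta_1I,\zeta_2I)$, where
$$\zeta_1=z-(t-s)(G_t(z)+\theta/z),\qquad \zeta_2=z-(t-s)G_t(z).$$
Gaussian integration by parts in $R_t-R_s$ gives the matrix Dyson equation
$$\tau\big(A(\zeta-\mathbf R_s)(z-\mathbf R_t)^{-1}\big)-\tau(A)\to0. \tag{A.1}$$
Here $A$ is any function of $R_s$ whose operator norm has bounded moments.

Fix $0<s<T$ and a spectral polynomial $F=f(R_s)$ of any of the three types. Let $\nu_t=\mu_t+\theta\boldsymbol\delta_0$ for the right type and $\nu_t=\mu_t$ otherwise. Write $(\cdot,\cdot)$ for the inner product of $L^2(\nu_t)$. Define $f_t$ by $\langle F,g(R_t)\rangle=(f_t,g)$ for all $g$ of the same type.

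By (A.1) and induction on the degree, the Cauchy transform of $f_t\nu_t$ is a real polynomial in $(t,z,\theta/z,G_t)$. Taking imaginary parts and dividing by $\operatorname{Im}G_t$ gives a polynomial $\Pi$ such that
$$f_t(x)=\Pi\big(t,x,\theta/x,\operatorname{Re}G_t(x),\operatorname{Im}G_t(x)\big)\qquad\mu_t\text{-a.e.} \tag{A.2}$$
So $f_t$ is continuous and bounded uniformly for $t\in[s,T]$. Put $F_t=f_t(R_t)$.

For a partition $s=t_0<\dots<t_J=T$, put
$$h_j=t_j-t_{j-1},\qquad d_j=R_{t_{j-1}}-R_{t_j},\qquad b_j=d_j+h_j\xi_{t_j}(R_{t_j}).$$
Let $\partial g_j[\cdot]$ denote the derivative of $R\mapsto g_j(R)$ at $R_{t_j}$.

**Lemma 2.** *For every $\varepsilon>0$ there is a finite set of polynomials from which, for every sufficiently fine partition, one can choose $g_1,\dots,g_J$ with*
$$\Big\|F-F_T-\sum_j\partial g_j[b_j]\Big\|^2\le\varepsilon,\qquad \sum_j\big\|F_{t_{j-1}}-F_{t_j}-\partial g_j[d_j]\big\|^2\le2\varepsilon .$$

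*Proof.* Applying Itô's formula to monomials shows that the limiting drift of $g(R_t)$ is $(\mathcal Gg)(R_t)$, where
$$\mathcal Gg(x)=\int g[x,x,y]\,d\mu_t(y)+\theta\Big(\frac{g'(x)}{2x}-\iota\,\frac{g(x)-g(0)}{x^2}\Big).$$
Here $\iota=0,1,\frac12$ for the left, right and odd types. Set $\xi_tg'=0$ at the atom of $\nu_t$. Since $\frac d{dt}\|g(R_t)\|^2=(g,\xi_tg')$, the rate of quadratic variation is
$$\mathcal E_t(g)=(g,\xi_tg'-2\mathcal Gg).$$

At $t=t_j$, integration by parts in $d_j$ gives $\langle F,\partial g[b_j]\rangle=h_j(f_t,\xi_tg'-2\mathcal Gg)$. Also $\|\partial g[b_j]\|^2=h_j\mathcal E_t(g)+O(h_j^{3/2})$. By Lemma 1(a) and the Brownian bridge formula, $\mathbb E[b_j\mid R_t,\,t\ge t_j]\approx0$. Therefore
$$\Big\|F-F_T-\sum_j\partial g_j[b_j]\Big\|^2=\|F-F_T\|^2-\sum_j\big(h_j\Psi_{t_j}(g_j)+O(h_j^{3/2})\big),$$
where $\Psi_t(g)=(2f_t-g,\ \xi_tg'-2\mathcal Gg)$.

Lemma 1(c) and weak continuity make $t\mapsto G_t$ continuous in $L^2(\mathbb R)$, so $\Psi_t(g)$ is continuous in $t$. Also $\Psi_t(0)=0$. By monotone convergence over finite sets of polynomials, the first claim follows once we prove
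$$\|F-F_T\|^2\le\int_s^T\sup_g\Psi_t(g)\,dt. \tag{A.3}$$

Approximation in $C^2$ allows smooth $g$ in this supremum. For smooth $g_t$ that are continuously differentiable in $t$, Itô's formula gives
$$\frac d{dt}\|F-g_t(R_t)\|^2=\Psi_t(g_t)+2\big(g_t-f_t,\ \xi_tg_t'-\mathcal Gg_t+\partial_tg_t\big). \tag{A.4}$$
Define $g_t$ by (A.2) with $G_t(x+i\kappa)$ in place of $G_t(x)$, and take its even or odd part as appropriate. If $\theta>0$, use a fixed cutoff inside the gap to make $g_t$ constant near $0$. The constant is $f_t(0)$ for the right type and $0$ otherwise. It is continuously differentiable in $t$, because $\theta f_t(0)=\langle F,\chi(R_t)\rangle$ for a smooth bump $\chi$.

The $H^{1/2}$ bound and Plancherel's identity give
$$\|G_t(\cdot+i\kappa)-G_t\|_{L^2}=o(\kappa^{1/2}),\qquad \|G_t'(\cdot+i\kappa)\|_{L^2}=O(\kappa^{-1/2}).$$
With $O$ in place of $o$, both hold uniformly in $t$. Thus $g_t-f_t$ is $o(\kappa^{1/2})$ in $L^2(\nu_t)$, and it vanishes at the atom.

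The continuity equation reads $\partial_tG_t=-G_tG_t'-\frac\theta2(G_t/z)'$. Hence $g_t'$ and $\partial_tg_t$ are $O(\kappa^{-1/2})$ in $L^2$ of a compact interval containing the supports. Finally,
$$\int g[x,x,y]\,d\mu_t(y)=g'(x)H(x)-\mathrm{p.v.}\!\int\frac{g(x)-g(y)}{(x-y)^2}\,q_t(y)\,dy .$$
The last integral is Calderón's first commutator. Its $L^2$ norm is at most $C\|g'\|_{L^2}\|q_t\|_\infty$ (Muscalu and Schlag, 2013, Chapter 4). So the last term of (A.4) tends to zero boundedly as $\kappa\to0$. Integrating gives (A.3).

The first claim holds for all $T$ and $\varepsilon$, so $F_t\approx\mathbb E[F\mid R_u,\,u\ge t]$. The terms $F_{t_{j-1}}-F_{t_j}-\partial g_j[b_j]$ are therefore asymptotically martingale differences. Their squared norms sum to at most $\varepsilon$. Since $\|b_j-d_j\|=O(h_j)$, the second claim follows. ∎

### A.3 Sampling Noise Behaves Like Gaussian Noise

Give each *site* $e=(i,j)$ an i.i.d. *mark* with finitely many values, independent of $L$ and $Z(\cdot)$. A *run* is a finite sequence
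$$X_0=0,\qquad S_k=W-X_k,\qquad N_k=\omega\circ S_k,\qquad X_{k+1}=g_k(W+N_k).$$
Here $\omega_e$ is a mean-zero function of the mark at $e$. Each $g_k$ is an odd polynomial with $\operatorname{div}(g_k;\mu_{\sigma^2+u_k})=0$, where $u_k=\|N_k\|^2$.

Call $X$ *white given* a σ-field $\mathcal H$ if the following hold uniformly over $\mathcal H$-measurable contractions $A,B$ with diagonal blocks $A_{ii},B_{ii}$:
$$\tau(\mathbf XA)\to0\ \text{ in }L^2,$$
$$\mathbb E[\tau(\mathbf XA\mathbf XB)\mid\mathcal H]-\|X\|^2\{\tau(A_{11})\tau(B_{22})+\tau(A_{22})\tau(B_{11})\}\to0\ \text{ in }L^1.$$

**Lemma 3.** *Consider finitely many runs.*

*(a) Jointly with $L$ and $Z(\cdot)$, the matrices $N$ have the limiting traces of a jointly Gaussian family independent of $L$ and $Z(\cdot)$. The covariances are $\langle N,N^\circ\rangle=\mathbb E[\omega_e\omega_e^\circ]\langle S,S^\circ\rangle$.*

*(b) $S\approx\bar S$, where $\bar S_e$ is the expectation of $S_e$ over the mark at $e$.*

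*(c) Suppose each mark has two independent components, and $\mathcal H$ is generated by everything except the second components. Then $N-\mathbb E[N\mid\mathcal H]$ is white given $\mathcal H$.*

*Proof.* **Step 1: reduction to independent entries.** A *path matrix* is a finite linear combination of matrices with entries
$$\sum_{i_1,\dots,i_{m-1}}w(i_0,\dots,i_m)\,(A_1)_{i_0i_1}\cdots(A_m)_{i_{m-1}i_m}.$$
The $A_a$ do not depend on the marks. The weight $w$ is a bounded function of the marks at sites formed from these indices, and this function is determined by the equality pattern of the indices. The class is closed under products, transposes, multiplication by $\omega$, the bar operation, and $\mathbb E[\cdot\mid\mathcal H]$.

By Möbius inversion, the expectation over marks of a trace is a bounded combination of unrestricted sums over quotient graphs of a cycle. These graphs have no cut edge. Each such sum is at most $Cn\prod\|A_a\|_{\rm op}$ (Mingo and Speicher, 2012). So path matrices have bounded normalized Schatten moments of every order.

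Couple $L$ with a standard Gaussian matrix $\Gamma$ that has the same singular vectors. Odd polynomials $\varphi(\Gamma)$, with limiting operator norm at most $K+1$, approximate $L$ arbitrarily well in $\|\cdot\|$. By the Schatten bounds and Hölder's inequality, the runs are continuous under this replacement. The adjustment of the linear coefficient of $g_k$ that keeps its divergence zero also tends to zero. All three conclusions pass to such limits. We may therefore assume $L=\varphi(\Gamma)$, so that all the $A_a$ are Gaussian.

Traces of path matrices then have variance $O(1)$. Indeed, two closed paths of total length $m$ contribute only if they share a row index and a column index and every step is repeated. Their union has at most $m/2+1$ vertices. Equality would make the paths edge-disjoint subtrees of a tree, and these share at most one vertex. So there are $O(n^{m/2})$ contributions, each $O(n^{-m/2})$.

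**Step 2: basic estimates.** Attach to each site its mark and its Gaussian entries. Attach also an independent $\mathcal N(0,1)$ label to each row. Let $\mathbb E_e$ average over site $e$, and let $\Delta_e=I-\mathbb E_e$. All variables below are polynomials of bounded degree. Their $L^a$ norms are therefore comparable (Mossel et al., 2010), and $O(\cdot)$ refers to any of these norms. The Hoeffding decomposition gives
$$\sum_e\mathbb E(\Delta_eV)^2\le C\,\mathbb EV^2,\qquad \mathbb E\Big(\sum_eV_e\Big)^2\le C\sum_e\mathbb EV_e^2\quad\text{if all }\mathbb E_eV_e=0. \tag{A.5}$$

All arrays below are equivariant under row and column permutations. We treat rows and columns as distinct index sets, and "square" means that both indices come from the same set. Symmetry and (A.5) have three consequences.

- A matrix with bounded Schatten moments has entries $O(n^{-1/2})$. The exception is the diagonal of a square matrix, whose entries are $O(1)$.
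- Such a matrix satisfies $\|\Delta_eX\|_F=O(n^{-1/2})$.
- If $i$ or $j$ is not an index of an array entry, then $\Delta_{ij}$ reduces its norm by a factor $O(n^{-1/2})$.

We also use the following *box estimate*. Suppose $\mathbb E\|T\|_F^2=O(1)$, where $T$ is indexed as $T_{i,j}$, $T_{(i,k),(j,l)}$ or $T_{(i,l),(j,k)}$. Here $i,k$ are rows and $j,l$ are columns. If $\mathbb E_{ij}$ annihilates each entry, then $\|T\|_{\rm op}\to0$.

To prove it, split $T$ by equality pattern. In the third indexing, the patterns with $i=k$ or $j=l$ are block diagonal with at least $p_1$ exchangeable blocks. For them $\mathbb E\operatorname{trace}(TT^\top)^2=O(1/n)$. In the other cases expand
$$\operatorname{trace}(TT^\top)^2=\sum T_{ab}T_{cb}T_{cd}T_{ad}.$$
The absolute values sum to $O(1)$, and terms where $(c,d)$ shares an index with $(a,b)$ contribute $O(1/n)$. In the remaining terms, each of the last three factors omits $i$ or $j$. Replacing these factors by their $\mathbb E_{ij}$ averages costs $O(n^{-1/2})$ in total and leaves expectation zero.

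**Step 3: words in a flat family.** Call a finite family $\mathcal N$ of $p_1\times p_2$ path matrices *flat* if $\mathbb E_eN_e=0$ for all $e$, and
$$\|N\circ N^\circ-n^{-1}c_{NN^\circ}\mathbf 1\mathbf 1^\top\|_{\rm op}\to0\qquad(N,N^\circ\in\mathcal N)$$
for constants $c_{NN^\circ}$. Consider words in $\mathcal N$, its transposes, and equivariant diagonal matrices with entries $O(1)$. For a $p_1\times p_2$ word $P$ and $e=(i,j)$, we claim
$$\Delta_eP_e=\sum_{P=ANB}A_{ii}N_eB_{jj}+O(1/n). \tag{A.6}$$

Apply the product rule
$$\Delta_e(AB)=(\Delta_eA)B+A\Delta_eB-(I+\mathbb E_e)(\Delta_eA\,\Delta_eB).$$
The second-order terms have Frobenius norm $O(1/n)$. A differentiated diagonal letter contributes $O(1/n)$ by Cauchy–Schwarz, because the word on one side of it is rectangular.

A differentiated $N$ or $N^\top$ contributes $\sum_fJ_f\Delta_eN_f$. For $f=(b,c)$, the coefficient $J_f$ is $A_{ib}B_{cj}$ or $A_{ic}B_{bj}$ respectively. The term $f=e$ gives the summand in (A.6) in the first case, and $O(n^{-3/2})$ in the second.

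For $f\ne e$ we have $J_f=O(n^{-1/2})$, so $\sum_{f\ne e}(\mathbb E_fJ_f)\Delta_eN_f=O(1/n)$ by (A.5). Moreover, $\Delta_fJ_f$ is $O(1/n)$ if $f$ shares an index with $e$, and $O(n^{-3/2})$ otherwise. Cauchy–Schwarz gives $\sum_{f\ne e}\Delta_fJ_f\,\Delta_eN_f=O(1/n)$. This proves (A.6).

Now let $A$ be a square word beginning with $N$, and let $\Lambda$ be a diagonal letter. Write $\operatorname{trace}(\Lambda A)=\sum_eN_eP_e$, and use $\mathbb EN_eP_e=\mathbb EN_e\Delta_eP_e$. By (A.6) and flatness, the diagonal matrix with entries
$$A_{ii}-\sum_{A=NA_1N^{\circ\top}A_2}c_{NN^\circ}\,\tau(A_1)\,(A_2)_{ii} \tag{A.7}$$
is asymptotically orthogonal to every $\Lambda$. Taking $\Lambda$ to be this matrix shows that (A.7) tends to zero in $L^2$. Words beginning with $N^\top$ are treated in the same way. A Gaussian family obeys the same recursion. So the diagonal entries of words in $\mathcal N$ converge to their Gaussian limits.

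Induction in (A.7) also shows that a square word containing one diagonal letter $\Lambda$ has diagonal $a\Lambda+b\,\tau(\Lambda)I+o(1)$. The constants do not depend on $\Lambda$, and the first term is absent if the word and $\Lambda$ have different index sets.

Apply this to $P\Lambda Q^\top$, for $p_1\times p_2$ words $P,Q$. Taking $\Lambda=I$ identifies $b=\langle P,Q\rangle$. With $T=P\circ Q-n^{-1}b\,\mathbf 1\mathbf 1^\top$, the vector $T\operatorname{diag}(\Lambda)$ has entries $o(1)$. Choose $\operatorname{diag}(\Lambda)=\sqrt n\,T^\top y$, where $y$ is the vector of row labels. Then $\mathbb E\|TT^\top\|_F^2\to0$, so
$$\|P\circ Q-n^{-1}\langle P,Q\rangle\mathbf 1\mathbf 1^\top\|_{\rm op}\to0. \tag{A.8}$$

**Step 4: induction along the runs.** The Gaussian matrices form a flat family, by the box estimate. Suppose each earlier $N$ satisfies $N\approx\omega\circ\bar S\in\mathcal N$. By the Schatten bounds, the next $S$ is approximately a polynomial in $\mathcal N$.

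By (A.6) and (A.7), $S_e$ depends on its own mark, to leading order, only through the preceding $N_e$. The coefficient is minus the divergence of the preceding $g_k$, which is zero. This gives (b).

Adjoin $\omega\circ\bar S$ to $\mathcal N$. In each entrywise product, split the factor that depends on the mark at $e$ into its mean and a centered part. Apply (A.8) to the first part and the box estimate to the second. The enlarged family is flat, with the covariances stated in (a). Step 3 now proves (a).

**Step 5: whiteness.** Replace $N$ by $\omega\circ\bar S$. Put $X=N-\mathbb E[N\mid\mathcal H]$ and $\Sigma_{ef}=\mathbb E[X_eX_f\mid\mathcal H]$. Let $X^\circ,N^\circ$ come from a run with resampled second components.

The trace of $XX^{\circ\top}$ has mean zero. By Step 1, $\mathbb E\|\Sigma\|_F^2=\mathbb E[\operatorname{trace}(XX^{\circ\top})^2]=O(1)$. This gives $\mathbb E\,\tau(\mathbf XA)^2=O(1/n)$.

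For $e\ne f$, decompose
$$\Sigma_{ef}=\Delta_e\Sigma_{ef}+\mathbb E_e\Delta_f\Sigma_{ef}+\mathbb E_e\mathbb E_f\Sigma_{ef}.$$
The box estimate applies to the first two arrays, in both four-index arrangements. The third is an average of $\Delta_fX_e\,\Delta_eX_f$, so its squared Frobenius norm is $O(1/n)$. The two arrangements are exactly those that occur in $\tau(\mathbf XA\mathbf XB)$. Hence the terms $e\ne f$ contribute $o(1)$, uniformly in $A$ and $B$.

The entries $\Sigma_{ee}$ form the matrix $\mathbb E[N\circ N-N\circ N^\circ\mid\mathcal H]$. By flatness, it is within $o(1)$ of $n^{-1}\|X\|^2\mathbf 1\mathbf 1^\top$ in operator norm. This gives the stated formula. ∎

### A.4 The Reduced Matrix Is a Posterior Mean

Let $\mathcal F=\sigma(Y,\Omega)$, $v=(1-\delta)/\delta$, $u=t^\star-\sigma^2$ and $M=u/v$. By (2.1), $M=1/\Phi(t^\star)-u$, so $\sigma^2\le M\le\|W\|^2$.

**Lemma 4.** *Let $R=\mathbb E[L+(t^\star/\sigma)Z\mid\mathcal F]$. Then $\mathbb E[Z/\sigma\mid\mathcal F]\approx\xi_{t^\star}(R)$. As $n\to\infty$ and then $D\to\infty$, we have $\|\widehat R-R\|\to0$ and $\widehat t\to t^\star$ in probability.*

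*Proof.* Let $\Phi_D(t)$ be the maximum of $2\operatorname{div}(h;\mu_t)-\int h^2d\mu_t$ over odd polynomials of degree at most $2D+1$. By Dini's theorem, $\Phi_D\uparrow\Phi$ locally uniformly. For the maximizer $h$, the polynomial $x-h/\Phi_D$ has zero divergence.

With these deterministic polynomials, Step 1 of Algorithm 1 is a run with $\omega=\Omega/\delta-1$ and $R^{(k)}=W+N_k$. Lemma 3 and integration by parts give
$$u_0=v\|W\|^2,\qquad u_{k+1}=v\big(1/\Phi_D(\sigma^2+u_k)-u_k\big).$$
The fitted coefficients in Algorithm 1 are continuous functions of spectral moments. By induction they converge to the deterministic ones, so it suffices to study the run.

The map $\psi(y)=v(1/\Phi(\sigma^2+y)-y)$ is continuous and nondecreasing. It fixes $u$, and $\psi(y)<y$ for $y>u$. The recursion stays in $[u,u_0]$, and its map converges uniformly to $\psi$. Hence $u_{D-1},u_D\to u$, and $\widehat t\to t^\star$. The estimator $\widehat R-u\xi_{t^\star}(\widehat R)$ of $W$ has limiting squared error $u-u^2\Phi(t^\star)=(1-\delta)M$.

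Now vary $\delta$. Let $\mathsf H_n(\delta)$ be $n^{-2}$ times the differential entropy of the observed entries of $\sqrt n\,W$, given $\Omega$. Let
$$M_n(\delta)=\mathbb E\|W-\mathbb E[W\mid\mathcal F]\|^2/(1-\delta).$$
This is the optimal error in predicting one entry of $\sqrt n\,W$ from the other observed entries. It is nonincreasing, lies in $[\sigma^2,C]$, and satisfies $\limsup M_n\le M$. The derivative $\mathsf H_n'(\delta)$ is the conditional entropy of that entry, so
$$2\mathsf H_n'(\delta)\le\log(2\pi eM_n(\delta)).$$

Equation (2.1) and Fubini's theorem give
$$\int_0^\delta\log(2\pi eM)=\int_0^\delta\log\frac{2\pi e\,x}{1-x}\,dx+\min_{t>\sigma^2}\Big\{\delta\log(t-\sigma^2)+\int_t^\infty\Big(\frac1{y-\sigma^2}-\Phi(y)\Big)dy\Big\}, \tag{A.9}$$
with the minimum at $t^\star$. As $\delta\to1$, the right side tends to
$$\log(2\pi e)+\int_0^\infty\Big(\frac1{1+y}-\Phi(\sigma^2+y)\Big)dy .$$
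By de Bruijn's identity and Lemma 1(a), this is $\lim2\mathsf H_n(1)$. The finite-$n$ versions of the bounds in Lemma 1(b) justify dominated convergence.

The upper bound on $\mathsf H_n'$ is thus asymptotically tight after integration over $[0,1]$, and hence over every subinterval. So $2\mathsf H_n(\delta)$ tends to (A.9). Also $M_n(\delta)\to M(\delta)$ for every $\delta$, by monotonicity and continuity. Pythagoras' theorem shows that $\widehat R-u\xi_{t^\star}(\widehat R)$ approaches $\mathbb E[W\mid\mathcal F]$.

As a function of $\sigma^2$, $2\mathsf H_n(\delta)$ is concave with derivative $\mathbb E\|\mathbb E[Z/\sigma\mid\mathcal F]\|^2$. By the envelope theorem, (A.9) has derivative $(1-\delta)/u=\Phi(t^\star)$. Derivatives of convergent concave functions converge wherever the limit is differentiable. Both $\langle Z/\sigma,\xi_{t^\star}(\widehat R)\rangle$ and $\|\xi_{t^\star}(\widehat R)\|^2$ also tend to $\Phi(t^\star)$. Hence $\xi_{t^\star}(\widehat R)$ approaches $\mathbb E[Z/\sigma\mid\mathcal F]$. Combining the two limits, $\widehat R$ approaches $\mathbb E[W+uZ/\sigma\mid\mathcal F]=R$. ∎

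The proof applies equally to $R^{(D-1)}$. Consequently the last step of the run approaches
$$X=R-\xi_{t^\star}(R)/\Phi(t^\star),\qquad S=W-X,\qquad R-W\approx\omega\circ S, \tag{A.10}$$
with $\|S\|^2=M$. The conclusions of Lemma 3 pass to these limits.

### A.5 Revealing the Population

For $t\in[\sigma^2,t^\star]$, put $\delta(t)=1-(t-\sigma^2)\Phi(t)$. Using i.i.d. uniform labels, choose nested Bernoulli masks $\Omega(t)$ of density $\delta(t)$, with $\Omega(t^\star)=\Omega$. Let $\mathcal F_t$ be generated by the masks at times in $[t,t^\star]$ and the entries of $W$ on $\Omega(t)$. Put
$$R_t=\mathbb E[L+(t/\sigma)Z\mid\mathcal F_t].$$
For $t<\sigma^2$, put $R_t=L+Z(t)$, and obtain $\mathcal F_t$ by adjoining this path on $[t,\sigma^2]$ to $\mathcal F_{\sigma^2}$. Information increases as $t$ decreases. Independent randomness may be added to every $\mathcal F_t$.

We use the notation of A.2 with $T=t^\star$. Partitions contain $\sigma^2$ whenever $s<\sigma^2$.

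**Lemma 5.** *This process has the following properties.*

*(I) Its joint limiting traces with $L$ are those of $L+Z(t)$. Also $\|R_t\|_{\rm op}\le C+o(1)$ in every $L^a$.*

*(II) $\mathbb E[b_j\mid\mathcal F_{t_j}]\approx0$.*

*(III) There are σ-fields $\mathcal H_j\supset\mathcal F_{t_j}$ such that, with $\bar d_j=\mathbb E[d_j\mid\mathcal H_j]$, the matrix $d_j-\bar d_j$ is white given $\mathcal H_j$. Moreover, $\sum_j\|\bar d_j\|^2\to0$ as the mesh tends to zero.*

*The denoising process $L+Z(t)$, $t\le t^\star$, with its reversed filtration, has the same properties.*

*Proof.* For denoising, (II) follows from Lemma 1(a). For (III), take $\mathcal H_j=\sigma(L,\mathcal F_{t_j})$. Then $\bar d_j=-h_jZ(t_j)/t_j$, and $d_j-\bar d_j$ is an independent Gaussian matrix. This also covers the steps below $\sigma^2$ in completion.

Above $\sigma^2$, (II) follows from Lemma 4 and the tower property. By Lemma 3(a), the matrices $R_t-W$ have the limiting traces of a Gaussian family with variances $t-\sigma^2$. For $s<t$, (II) and $\int x\xi_t\,d\mu_t=1$ give $\langle R_s,R_t\rangle=\|R_t\|^2-(t-s)$. The covariance is therefore Brownian. The operator norm bound follows from Jensen's inequality. This proves (I).

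For (III), let $\mathcal H_j$ be generated by $\mathcal F_{t_j}$ and all variables other than the masks. The next mask is obtained by adding an independent Bernoulli set, so whiteness follows from Lemma 3(c). It remains to bound $\|\bar d_j\|\le\sqrt{h_j}$ more sharply. We may discard the single step ending at $\sigma^2$.

Let the subscript $j$ denote the quantities of A.4 at density $\delta(t_j)$. Then $\mathbb E[\omega_{j-1}\mid\mathcal H_j]=(v_{j-1}/v_j)\,\omega_j$. By (A.10) and Lemma 3(b),
$$\bar d_j\approx\omega_j\circ\Big(\frac{v_{j-1}}{v_j}\mathbb E[S_{j-1}\mid\mathcal H_j]-S_j\Big).$$
Each entry of the bracket is asymptotically independent of its own mark. Therefore
$$\|\bar d_j\|\le\sqrt{v_j}\,\big\|\mathbb E[X_{j-1}-X_j\mid\mathcal H_j]\big\|+C\,\frac{v_j-v_{j-1}}{\sqrt{v_j}}. \tag{A.11}$$
The squares of the last term have a sum that tends to zero with the mesh. To see this, separate the steps with $v_j$ below a small constant.

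Lemma 3(a) and (I) give $\langle S_j,S_{j-1}\rangle=M_{j-1}$. Lemma 1(b) gives $v_j-v_{j-1}\ge\sigma^2\Phi(t^\star)h_j/t^\star$. Hence, with $\lambda=1-\sigma^4\Phi(t^\star)/t^\star<1$,
$$v_j\|X_{j-1}-X_j\|^2=h_j-(v_j-v_{j-1})M_{j-1}\le\lambda h_j. \tag{A.12}$$

Apply Lemma 2 to $F=R_{\sigma^2/2}$, for which $F_t\approx R_t-(t-\sigma^2/2)\xi_t(R_t)$. The matrix $X$ in (A.10) is a combination of $R_t$ and $F_t$ with Lipschitz coefficients. By (I), for fine partitions,
$$X_{j-1}-X_j=\partial g_j[d_j]+\mathrm{err}_j,\qquad \sum_j\|\mathrm{err}_j\|^2\le C\varepsilon,$$
where the $g_j$ range over a bounded set of polynomials of bounded degree.

Put $\mathcal E_j=\mathcal E_{t_j}(g_j)$. We have $\|\partial g_j[d_j]\|^2=h_j\mathcal E_j+O(h_j^{3/2})$. Whiteness gives $\|\partial g_j[d_j-\bar d_j]\|^2=(h_j-\|\bar d_j\|^2)\mathcal E_j$. Subtracting,
$$\|\partial g_j[\bar d_j]\|^2=\mathcal E_j\|\bar d_j\|^2+O(h_j^{3/2}).$$
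Thus (A.11) and (A.12) become
$$\|\bar d_j\|\le\sqrt{v_j\mathcal E_j}\,\|\bar d_j\|+\epsilon_j,\qquad \sqrt{v_j\mathcal E_jh_j}\le\sqrt{\lambda h_j}+\epsilon_j,$$
where $\sum\epsilon_j^2\le C\varepsilon$ for fine partitions. Since $\|\bar d_j\|\le\sqrt{h_j}$, we obtain $\|\bar d_j\|\le2\epsilon_j/(1-\sqrt\lambda)$. This proves (III). ∎

### A.6 Proof of Theorem 4

Consider the two processes of Lemma 5, and let the $B_a$ be $\mathcal F_{t^\star}$-measurable contractions. Call a statistic *determined* if, for every $\varepsilon>0$, there is a polynomial $Q$ with the following two properties.

- Its arguments are normalized traces of words in $\mathbf R_{t^\star}$, the $B_a$, and the two block projections.
- For both processes and all sequences $B$, the upper limit of the probability that the statistic differs from $Q$ by more than $\varepsilon$ is at most $\varepsilon$.

Sums and products of determined statistics are determined. We show by induction on $k$ that
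$$\tau(F^1B_1\cdots F^kB_k)$$
is determined, for all $0<s\le t^\star$ and all spectral polynomials $F^a$ of $R_s$ or their transposes. Each $F^a$ is placed in its block of the dilation.

By (I), Lemma 2 holds for both processes. Together with (II), it gives $F^a_t\approx\mathbb E[F^a\mid\mathcal F_t]$. Fix $\varepsilon$, take the polynomials from Lemma 2, and take a partition that is sufficiently fine for both processes. Put
$$\pi_j=\tau(F^1_{t_j}B_1\cdots F^k_{t_j}B_k).$$
Then $\pi_0$ approximates our statistic, and $\pi_J$ is determined. Expand $\pi_{j-1}-\pi_j$ in the increments
$$I_j^a=F^a_{t_{j-1}}-F^a_{t_j}=\partial g_j^a[d_j]+\mathrm{err}^a_j .$$
All other factors are $\mathcal F_{t_j}$-measurable. Their operator norms are bounded independently of $\varepsilon$.

*Linear terms.* These are asymptotically martingale differences, so they are orthogonal for different $j$. The contribution of $d_j-\bar d_j$ vanishes by whiteness. The limiting second moment of their sum is therefore at most $C\varepsilon+C_\varepsilon\sum\|\bar d_j\|^2$. By (III), this is $O(\varepsilon)$ for fine partitions. For $k=1$ there are no other terms, and we obtain
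$$\tau(FB)-\tau(F_{t^\star}B)\to0\quad\text{in }L^2. \tag{A.13}$$

*Terms of order at least three.* Hölder's inequality bounds their sum by $C\sum_{j,a}\tau|I^a_j|^3$. By (I), its limit can be computed for $L+Z(t)$. There $\|\partial g^a_j[d_j]\|_{\rm op}\le C_\varepsilon\sqrt{h_j}\le1$ in the limit, so $\|\mathrm{err}^a_j\|_{\rm op}\le C$. The sum is at most $C\varepsilon+C_\varepsilon\sum h_j^{3/2}$.

*Quadratic terms.* We have $\sum_j\|I^a_j\|^2\le\|F^a\|^2$. By Cauchy–Schwarz, dropping the errors costs $O(\sqrt\varepsilon)$. Each remaining term has $L^2$ norm at most $C_\varepsilon h_j$. Replacing these terms by their conditional expectations given $\mathcal F_{t_j}$ costs $C_\varepsilon(\sum h_j^2)^{1/2}$.

Condition first on $\mathcal H_j$ and apply whiteness. Up to $C_\varepsilon\|\bar d_j\|^2$, the conditional expectation is $h_j$ times a sum of products of two traces. The formula is the same for both processes. The two increments occupy different positions of the original word, so each trace contains between $1$ and $k-1$ of the matrices $B_a$. Its other factors are continuous spectral functions of $R_{t_j}$. After polynomial approximation, these traces are determined by induction.

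Letting the mesh and then $\varepsilon$ tend to zero completes the induction. Since $\|R_s-L\|_{\rm op}=O(\sqrt s)$ for $s<\sigma^2$, the statistic $\tau(P(\mathbf L,B))$ is determined.

It remains to compare the two populations. By a diagonal argument and Lemma 4, it suffices to consider sequences along which $\|\widehat R-R_{t^\star}\|\to0$ and $\widehat t\to t^\star$ in probability. Let
$$O=\operatorname{diag}(\widehat UU^{\circ\top},\widehat VV^{\circ\top}),\qquad B_a^\circ=O^\top B_aO .$$
Given $(Y,\Omega)$, embed $(L^\circ,R^\circ)$ in a denoising process whose time is rescaled by $\widehat t/t^\star\to1$. The matrices $B^\circ$ are measurable at its starting time $t^\star$. Likewise, $B$ is admissible for completion once we adjoin the independent pair $(L^\circ,Z^\circ)$. So, with the same $Q$,

- $\tau(P(\mathbf L,B))$ is close to $Q(\mathbf R_{t^\star},B)$;
- $\tau(P(\widetilde{\mathbf L},B))=\tau(P(\mathbf L^\circ,B^\circ))$ is close to $Q(\mathbf R^\circ,B^\circ)=Q(O\mathbf R^\circ O^\top,B)$.

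The matrix $O\mathbf R^\circ O^\top$ is the dilation of $\widehat U\Sigma^\circ\widehat V^\top$. Both $\Sigma^\circ$ and $\widehat\Sigma$ have limiting spectral law $\mu_{t^\star}$ and convergent second moments, so $\|\widehat U\Sigma^\circ\widehat V^\top-R_{t^\star}\|\to0$. The two values of $Q$ therefore agree in the limit. The traces in (3.1) are bounded, so convergence in probability gives the theorem. ∎

### A.7 Proof of Theorem 5

Let $A_1$ and $A_2$ be the projections onto the complements of the population column and row spaces, placed in their blocks. Since $A_i\mathbf L=0$, (A.1) with $s=0$ gives
$$\tau\big(A_i(z-\mathbf R_{t^\star})^{-1}\big)\to(\beta_i-\rho)/\zeta_i(z).$$
On the real line, $\operatorname{Im}\zeta_i=\pi t^\star q_{t^\star}$. Stieltjes inversion yields $\langle A_i,g(R_{t^\star})\rangle=\int\ell_ig\,d\nu^i$. In particular, the functions in Definition 3 take values in $[0,1]$.

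Because $r/n\to\mu_0(\mathbb R\setminus\{0\})$, spectral polynomials of $R_s$ with small $s$ approximate $A_i$ in $\|\cdot\|$. The map $F\mapsto f_{t^\star}$ is an $L^2$ contraction. Hence (A.13) gives
$$\tau(A_iB)-\tau(\ell_i(R_{t^\star})B)\to0, \tag{A.14}$$
uniformly over data-dependent contractions $B$. For any $E_1,E_2$,
$$\operatorname{trace}\big(\mathcal P_{\widehat T}(E_1\otimes E_2)\big)=\operatorname{trace}E_1\operatorname{trace}E_2-\operatorname{trace}(\mathcal P_{\widehat{\mathcal C}^\perp}E_1)\operatorname{trace}(\mathcal P_{\widehat{\mathcal R}^\perp}E_2).$$
Together with (A.14) and Lemma 4, this proves (a).

For $E_i=A_i$, the last expression is nondecreasing in $\tau(\mathcal P_{\widehat{\mathcal C}}A_1)$ and in $\tau(\mathcal P_{\widehat{\mathcal R}}A_2)$. By (A.14) and Ky Fan's principle, these are at least $a_1(\widehat k/n)-o_{\mathbb P}(1)$ and $a_2(\widehat k/n)-o_{\mathbb P}(1)$. The stated eigenvectors attain both bounds. This proves (b).

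For (c), fix $c>0$. When $\widehat k\ge cn$, part (b) compares the false discovery proportion and the normalized true discovery with the point $(\mathsf f/\mathsf d,\mathsf d-\mathsf f)(\widehat k/n)$. When $\widehat k<cn$, compare them with $(0,0)$. Taking expectations gives a point $(x,y)\in\mathcal K$ with
$$x\le\mathrm{FDR}+o(1),\qquad y\ge n^{-2}\mathrm{PW}-(\beta_1+\beta_2)c-o(1).$$
Compactness of $\mathcal K$ and $c\to0$ give the upper bound.

Conversely, move an optimal point of $\mathcal K$ slightly towards $(0,0)$. Approximate it by a finite mixture of the generating points with $x<\alpha$ and $y>\mathrm{PW}^\star(\alpha)-\varepsilon$. Draw $\kappa$ from this mixture, with $\kappa=0$ for the point $(0,0)$, and set $\widehat k=\min(\lfloor\kappa n\rfloor,p_1)$. Part (b) with $D$ large completes the proof. ∎
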